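# Cycle-theoretic connectivity with a base locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the rational Chow groups of the generic hypersurface of large degree through an arbitrary closed subset. We then show that smooth hypersurfaces of any fixed degree $d\ge3$ contain the Chow groups of all varieties, in nearly every dimension that the connectivity conjectures leave free. As a consequence, the injectivity conjecture of Bloch and Beilinson for zero-cycles on smooth hypersurfaces implies Grothendieck's standard conjectures in characteristic zero. For all cycles on smooth cubics, it also implies the weak Lefschetz conjecture for Chow groups and Nori's conjecture.

## Introduction

Paranjape [20] examines three conjectures which say that a hypersurface should have no more cycles than its cohomology allows: weak Lefschetz for Chow groups, Nori's conjecture for large degree, and a conjecture for small degree. We ask what becomes of the cycles that a hypersurface is *made* to contain. Chow groups have rational coefficients throughout, and $h$ is the hyperplane class.

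Prescribed points, or two skew lines, are independent in the Chow group of a general hypersurface of large degree through them [20, §3]. Noether–Lefschetz theorems with a base locus, such as [6], treat cohomology classes in the middle dimension. These results detect cycles by Hodge theory, which is not known to detect them all. Our first theorem applies to every cycle, over any field (see (3.1)).

**Theorem 0.1.** *Let $Z$ be a proper closed subset of a variety $X\subset\mathbf P^n$, of codimension at least 2 in $\mathbf P^n$ and defined there by forms of degree $e$. Let $Y$ be the generic hypersurface section of $X$ of degree $d\ge(n+2)e$ containing $Z$. Then*
$$\mathrm{CH}_j(Z)/h\,\mathrm{CH}_{j+1}(Z)\;\xrightarrow{\ \sim\ }\;\operatorname{coker}\big(\mathrm{CH}_{j+1}(X)\to\mathrm{CH}_j(Y)\big).$$
*The map remains injective when the field of definition of $Y$ is enlarged.*

A smooth hypersurface of degree $d$ in $\mathbf P^n$ should have $\mathrm{CH}_l=\mathbf Q$ for $l<[n/d]$ and for $l>(n-1)/2$. Parts of these ranges are established in [20], [8] and [19]. Between them the opposite extreme occurs (see (4.2) and (4.3)).

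**Theorem 0.2.** *Let $V$ be a quasi-projective scheme over a field $k$, and let $j\ge0$ and $d\ge3$. There is a constant $C$ with the following property. Whenever $n/d+C\le l\le n/2-C$, the group $\mathrm{CH}_j(V)$ embeds in $\mathrm{CH}_l(X)$ for some smooth hypersurface $X\subset\mathbf P^n$ of degree $d$ over a purely transcendental extension of $k$.*

These embeddings respect cycle classes, and this gives our main application. A cycle is *Hodge-trivial* if some spread of it over $\overline{\mathbf Q}$ has zero cohomology class and zero Abel–Jacobi invariant (see (1.5)). The Bloch–Beilinson injectivity conjecture says that such cycles on smooth projective varieties vanish. It is usually assumed together with the Hodge conjecture or the standard conjectures (see [10], [15], [22]).

**Theorem 0.3.**

1. *Suppose that Hodge-trivial zero-cycles vanish on all smooth hypersurfaces. Then the standard conjectures hold for all smooth complex projective varieties.*
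2. *Suppose that Hodge-trivial cycles vanish on all smooth hypersurfaces of one degree $d\ge3$. Then they vanish on all quasi-projective varieties, singular ones included. Moreover, the standard conjectures, the weak Lefschetz conjecture for Chow groups and Nori's conjecture all hold over $\mathbf C$.*

We do not prove the conjectures of [20] outright. Theorems 0.1 and 0.2 are unconditional, while Theorem 0.3 consists of implications between conjectures.

Section 1 collects the tools and Section 2 proves the basic injectivity lemma. Sections 3 and 4 treat large and small degree. Section 5 proves Theorem 0.3.

Several ingredients are borrowed. The symbol in Section 2 is the one Nesterenko and Suslin [17] attach to a point of a simplex in Bloch's higher Chow groups. Similar symbols on toric hypersurfaces are studied in [7]. Schoen [23] and Schreieder [24] prove injectivity of exterior products by degeneration, for torsion classes. Lemma 1.3 is the usual argument for generically defined cycles (compare [25]), and Lemma 4.1 is an affine form of the Cayley trick (compare [12]).

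## 1. Preliminaries

Schemes are separated and of finite type over a field, and closed subsets are taken reduced. Milnor $K$-groups are tensored with $\mathbf Q$. The *generic* member of a vector space $B$ of sections is the one defined over $k(B)$. For $Z\subset\mathbf P^m$ put
$$\overline{\mathrm{CH}}_j(Z)=\mathrm{CH}_j(Z)/h\,\mathrm{CH}_{j+1}(Z).$$
A Veronese re-embedding does not change this group.

**Fact 1.1.** For a field extension $K/k$, the map $\mathrm{CH}(X)\to\mathrm{CH}(X_K)$ is injective [3, Appendix to Lecture 1]. It is bijective if the extension is purely transcendental.

**Lemma 1.2.** *Let $B$ be an affine space over $k$, let $U\times B\subset\mathcal X$ be a closed embedding of $B$-schemes, and let $z\in\mathrm{CH}(U)$. If $z$ vanishes in the Chow group of the generic fibre of $\mathcal X$, then it vanishes in that of the fibre over every field-valued point of $B$.*

*Proof.* After extending $k$ we may assume that the point is the origin. Specialising one coordinate at a time, we may assume $B=\mathbf A^1$.

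The class of $z\times B$ in $\mathcal X$ is a sum of classes supported on closed fibres. Intersection with the principal pseudo-divisor $t=0$ kills all such classes, and it takes $z\times B$ to $z$ [9, §2.3]. No flatness is needed. ∎

**Lemma 1.3.** *Let $B$ be a finite-dimensional space of sections generating a line bundle on $V$, and let $Y$ be the zero scheme of its generic member. Then the Gysin map $\mathrm{CH}_{j+1}(V)\to\mathrm{CH}_j(Y)$ is onto. In particular, if $Z\subset\mathbf P^m$ and $H$ is the generic hyperplane, defined over $k_1$, then*
$$\overline{\mathrm{CH}}_j(Z)\cong\mathrm{CH}_j(Z_{k_1}\setminus H).$$

*Proof.* The universal zero scheme is a vector bundle over $V$, and its Chow groups surject onto those of $Y$. The second assertion follows from the localisation sequence and (1.1). ∎

**Fact 1.4** (Rost [21, §§3–5 and 8]). The groups
$$C_j(X)=\bigoplus_{\dim x=j}K^M_*(k(x))$$
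form a complex whose differential $\mathrm d$ is given by residues and norms. Its homology $A_j(X)$ has $\mathrm{CH}_j(X)$ as the part of degree zero.

Proper push-forward and flat pull-back commute with $\mathrm d$. There are long exact localisation sequences, and pull-back to an affine bundle is an isomorphism on homology. The residue at $t=0$,
$$\partial_t:C_j(X_{k(t)})\to C_j(X),$$
commutes with $\mathrm d$ up to sign and takes $\{t\}\cdot\alpha_{k(t)}$ to $\alpha$.

We next recall the cycle class map. For a scheme $S$ over $\overline{\mathbf Q}\subset\mathbf C$, let $\mathcal H_j(S)$ be its absolute Hodge homology ([2]; see also [11]). It is an extension
$$0\to\operatorname{Ext}^1_{\rm MHS}\big(\mathbf Q(j),H^{\rm BM}_{2j+1}(S)\big)\to\mathcal H_j(S)\to\operatorname{Hom}_{\rm MHS}\big(\mathbf Q(j),H^{\rm BM}_{2j}(S)\big)\to0 .$$
These groups have proper push-forward and smooth pull-back. For closed $S'\subset S$, the sequence $\mathcal H_j(S')\to\mathcal H_j(S)\to\mathcal H_j(S\setminus S')$ is exact. On smooth varieties they also have products, arbitrary pull-backs and a projective bundle formula.

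The class map $\mathrm{cl}:\mathrm{CH}_j(S)\to\mathcal H_j(S)$ respects all these operations. It is bijective on a product of Grassmannians.

**Definition 1.5.** Let $S$ be a scheme over a field $K$ finitely generated over $\overline{\mathbf Q}$. A class $z\in\mathrm{CH}(S)$ is *Hodge-trivial* if it extends to a class killed by $\mathrm{cl}$ on some model $\mathcal S\to B$. Here $B$ is a smooth variety over $\overline{\mathbf Q}$ with function field $K$.

The vanishing of Hodge-trivial classes on smooth projective varieties would follow from the Hodge conjecture together with the injectivity of the Abel–Jacobi map over $\overline{\mathbf Q}$ (see [15], [22]).

## 2. Cycles that miss the faces of a simplex

Let $q\ge1$ and let $F=k(a_1,\dots,a_q)$ be purely transcendental over $k$. On $\mathbf A^q_F$, with coordinates $v_1,\dots,v_q$, put
$$a_0=1-\sum_{i\ge1}a_i,\qquad v_0=-\sum_{i\ge1}v_i,\qquad u_i=a_i+v_i .$$
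Thus $u_0+\dots+u_q=1$.

**Lemma 2.1.** *Let $T\subset\mathbf A^q_F$ be a closed subscheme which contains the origin and on which every $u_i$ is invertible. For any $k$-scheme $U$, the map*
$$\mathrm{CH}_j(U)\to\mathrm{CH}_j(U_F\times T),\qquad z\mapsto z\times0,$$
*is injective.*

*Proof.* Let $\xi=\{u_1/u_0,\dots,u_q/u_0\}$ and let $\pi:U_F\times\mathbf P^q\to U_F$ be the projection. For a $j$-cycle $\sum n_x[x]$ on $U_F\times T$, put
$$\rho\Big(\sum n_x[x]\Big)=\sum n_x\,\pi_*\big(\xi(x)\big)\in C_j(U_F).$$
We claim that $\rho$ takes rationally trivial cycles to boundaries.

Let $W\subset U_F\times T$ be a closed subvariety of dimension $j+1$ and let $\varphi\in F(W)^*$. Regard $\{\varphi\}\xi$ as an element of $C_{j+1}(U_F\times\mathbf P^q)$. At a point $x$ of codimension one in $W$, its differential has component $\operatorname{ord}_x(\varphi)\,\xi(x)$.

Since $T$ is closed in $\mathbf A^q$, the remaining components come from discrete valuations $\nu$ of $F(W)$ with $\min_i\nu(u_i)<0$. Fix such a $\nu$, let $I$ be the set of indices attaining the minimum, and choose $i_0\in I$. With rational coefficients we have
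$$\xi=\pm\prod_{i\ne i_0}\{-u_i/u_{i_0}\}.$$
The entries indexed by $I\setminus\{i_0\}$ are units for $\nu$. Dividing $\sum u_i=1$ by $u_{i_0}$ shows that their residue classes have sum 1. The symbol of these residue classes is therefore zero [16, Lemma 1.3], and so $\partial_\nu(\{\varphi\}\xi)=0$. Hence
$$\rho(\operatorname{div}\varphi)=\pi_*\,\mathrm d(\{\varphi\}\xi)=\mathrm d\,\pi_*(\{\varphi\}\xi),$$
which proves the claim.

Put $b_i=a_i/a_0$, so that $F=k(b_1,\dots,b_q)$. If $z\times0$ is rationally trivial, then $\rho(z\times0)=\{b_1,\dots,b_q\}\cdot z_F$ is a boundary. Applying $\partial_{b_1},\dots,\partial_{b_q}$ in turn, we find that $z$ is a boundary in $C_j(U)$. So $z$ is rationally trivial. ∎

## 3. Hypersurfaces of large degree

**Theorem 3.1.** *Let $Z\subset X\subset\mathbf P^n_k$ and $d$ be as in (0.1). Let $B$ be the space of forms of degree $d$ vanishing on $Z$, and let $Y\subset X_{k(B)}$ be cut out by its generic member. The map*
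$$\overline{\mathrm{CH}}_j(Z)\to\mathrm{CH}_j(Y_K)\big/\,Y\cdot\mathrm{CH}_{j+1}(X_K)$$
*is injective for every field $K\supset k(B)$, and bijective for $K=k(B)$.*

*Proof.* For $z'\in\mathrm{CH}_{j+1}(Z)$ we have $Y\cdot z'=d\,hz'$, so the map is well defined. Surjectivity over $k(B)$ follows from (1.3) applied to $X\setminus Z$.

Suppose that $z\in\mathrm{CH}_j(Z)$ maps to zero. Push the relation forward to the generic hypersurface $Y'\subset\mathbf P^n$ of $B$. There $z$ is a rational multiple of $h^{n-1-j}$, and by (1.1) this already holds over $k(B)$. Note that $n-1-j\ge1$.

Let $H$ be the generic hyperplane, defined over $k_1$, and put
$$A=\mathbf P^n_{k_1}\setminus H,\qquad U=Z_{k_1}\cap A .$$
Then $z|_U$ vanishes on $Y'\cap A$. By (1.2), it vanishes in the Chow group of $\{f=0\}\subset A$ for *every* member $f$ of $B$ over any extension of $k_1$. We now choose a suitable member.

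Let $q=n+1$. General linear combinations of the equations of $Z$ give polynomials $g_1,\dots,g_q$ on $A$, of degree at most $e$, with common zero set $U$. Put $g_0=-\sum_{i\ge1}g_i$, and use the notation of Section 2 over the ground field $k_1$. Over $F(t)$ let
$$f=\prod_{i=0}^q\Big(a_i+\frac{g_i}{t}\Big)-\prod_{i=0}^qa_i .$$
Its degree is at most $(n+2)e\le d$, and its homogenisation in degree $d$ vanishes on $Z$. So $f$ is a member of $B$.

Let $T\subset\mathbf A^q_F$ be defined by $\prod u_i=\prod a_i$, and consider the family
$$\mathcal Y=\{(x,v,t)\in A_F\times T\times\mathbf A^1:\ tv_i=g_i(x)\text{ for }1\le i\le q\}$$
over $\mathbf A^1$. It contains $U_F\times0\times\mathbf A^1$. Its generic fibre is $\{f=0\}$, and its fibre over $t=0$ has underlying set $U_F\times T$.

By (1.2), the class $z|_U\times0$ vanishes on $U_F\times T$. Lemma 2.1 gives $z|_U=0$, and then (1.3) gives $z\in h\,\mathrm{CH}_{j+1}(Z)$. ∎

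**Remark 3.2.** Suppose that $Z$ lies in a linear subspace $\Lambda$ with $n>2\dim\Lambda$. Then the generic hypersurface of any degree $d\ge2$ through $Z$ is smooth.

It suffices to check this for hypersurfaces through $\Lambda$. To be singular at a given point off $\Lambda$ is $n+1$ linear conditions. At a given point of $\Lambda$ it is $n-\dim\Lambda>\dim\Lambda$ conditions.

Thus, after enlarging $n$, Theorem 3.1 embeds $\overline{\mathrm{CH}}_j(Z)$ in $\mathrm{CH}_j(Y)/\mathbf Qh^{n-1-j}$ for a smooth hypersurface $Y$, however singular $Z$ may be.

## 4. Hypersurfaces of small degree

To keep the degree fixed, we cut out $T$ by several short products and combine the equations by means of multipliers.

**Lemma 4.1.** *Let $W\subset\mathbf A^M$ be the zero set of $g_1,\dots,g_R$, and let $X_0\subset\mathbf A^M\times\mathbf A^R$ be that of $\sum y_ig_i$. For $j+1<M$, the map*
$$\mathrm{CH}_j(W)\to\mathrm{CH}_{j+R}(X_0),\qquad z\mapsto z\times\mathbf A^R,$$
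*is injective.*

*Proof.* Write $W^c$ and $X_0^c$ for the open complements. The homology $A_*$ of an affine space vanishes below the top dimension. So the boundary maps give isomorphisms
$$A_{j+1}(W^c)\cong A_j(W),\qquad A_{j+R+1}(X_0^c)\cong A_{j+R}(X_0).$$
Under these, our map is pull-back along the projection $X_0^c\to W^c$.

Now $X_0^c\cong E\times\mathbf G_m$, where $E=\{\sum y_ig_i=1\}$ is an affine bundle over $W^c$. Pull-back to $E$ is bijective. Pull-back from $E$ to $E\times\mathbf G_m$ has the left inverse $\partial_t\circ\{t\}$. ∎

**Theorem 4.2.** *Let $Z\subset\mathbf P^m_k$ be the zero set of $r$ quadrics. Let $d\ge3$, $s\ge1$ and*
$$2(m+r+s)<n<m+r+sd .$$
*Let $\widehat Z\subset\mathbf P^{m+r+s}\subset\mathbf P^n$ be the cone over $Z$ with vertex $\mathbf P^{r+s-1}$. The generic hypersurface $X$ of degree $d$ through $\widehat Z$ is smooth, and taking cones gives an injection*
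$$\overline{\mathrm{CH}}_j(Z)\to\mathrm{CH}_l(X)/\mathbf Qh^{n-1-l},\qquad l=j+r+s .$$

*Proof.* Smoothness follows from (3.2). Write $\widehat z$ for the cone over $z$. We have $\widehat{hz'}=h\widehat{z'}=\frac1dX\cdot\widehat{z'}$, so the map is well defined.

Put $q=n-m-r-s$. Choose coordinates $(x:v:y)$ on $\mathbf P^n$ in which $\widehat Z$ is defined by $v_1=\dots=v_q=0$ and the quadrics in $x$. Remove a generic hyperplane $H(x)=0$, defined over $k_1$. What remains is $A=\mathbf A^m\times\mathbf A^q\times\mathbf A^{r+s}$, and
$$\widehat Z\cap A=U\times0\times\mathbf A^{r+s},\qquad U=Z_{k_1}\setminus H .$$
Let $g_1,\dots,g_r$ be the dehomogenised quadrics.

The inequalities give $s\le q+1\le s(d-1)$. So we can partition $\{0,\dots,q\}$ into nonempty sets $I_1,\dots,I_s$ of size at most $d-1$. In the notation of Section 2 over $k_1$, put
$$g_{r+\mu}=\prod_{i\in I_\mu}u_i-\prod_{i\in I_\mu}a_i\qquad(1\le\mu\le s).$$
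These $s$ equations define a scheme $T$ as in (2.1). The polynomial $f=\sum_{i=1}^{r+s}y_ig_i$ has degree at most $d$, and its homogenisation in degree $d$ vanishes on $\widehat Z$.

Suppose that $\widehat z$ is a multiple of $h^{n-1-l}$ on $X$. Then it vanishes on $X\cap A$. By (1.2), the class $z|_U\times0\times\mathbf A^{r+s}$ vanishes on $\{f=0\}$. By (4.1), the class $z|_U\times0$ vanishes on $U_F\times T$. Lemmas 2.1 and 1.3 now give $z\in h\,\mathrm{CH}_{j+1}(Z)$. ∎

We pass to open varieties by adjoining a whole hyperplane at infinity.

**Construction 4.3.** Let $V$ be quasi-projective. By Jouanolou's lemma [13], there is an affine bundle $\widetilde V\to V$, of some rank $N$, whose total space is affine. Embed $\widetilde V$ as a closed subscheme of $\mathbf A^{m_0}=\mathbf P^{m_0}\setminus H_0$, with $m_0\ge j+N+2$. Put
$$Z=\widetilde V\cup H_0,$$
a closed subset of $\mathbf P^{m_0}$.

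The subgroup $h\,\mathrm{CH}_{j+N+1}(Z)$ is supported on $H_0$ and contains the class of a $(j+N)$-plane in $H_0$. It is therefore the image of $\mathrm{CH}_{j+N}(H_0)$. Hence
$$\overline{\mathrm{CH}}_{j+N}(Z)\cong\mathrm{CH}_{j+N}(\widetilde V)\cong\mathrm{CH}_j(V).$$

*Proof of (0.2).* By a Veronese map, re-embed this $Z$ in some $\mathbf P^m$ as the zero set of $r$ quadrics. Take $C=m+r+j+N+1$ and $s=l-j-N-r$. Then $sd>n$ and $m+r+s<n/2$, so (4.2) applies to $\overline{\mathrm{CH}}_{j+N}(Z)$. Finally, $\mathrm{CH}_l(X)/\mathbf Qh^{n-1-l}$ is isomorphic to the subgroup of classes of degree zero. ∎

## 5. The conjecture of Bloch and Beilinson

We name the two hypotheses of Theorem 0.3. Both concern fields finitely generated over $\overline{\mathbf Q}$.

- $(\mathrm H_0)$: Hodge-trivial zero-cycles vanish on all smooth hypersurfaces.
- $(\mathrm H^d)$: Hodge-trivial cycles vanish on all smooth hypersurfaces of degree $d$, where $d\ge3$ is fixed.

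**Lemma 5.1.** *Let $Z\subset\mathbf P^m_K$ be closed and let $z\in\mathrm{CH}_j(Z)$ be Hodge-trivial. Assume either $(\mathrm H^d)$, or $(\mathrm H_0)$ and $j=0$. Then $z\in h\,\mathrm{CH}_{j+1}(Z)$.*

*Proof.* Map $z$ to a smooth hypersurface, using (4.2) in the first case and (3.2) in the second. On suitable models this map is a composite of smooth pull-backs and proper push-forwards. In particular, the cone over a cycle is obtained by pulling back to a projective bundle and pushing forward.

The image of $z$ is therefore Hodge-trivial, hence zero. The injectivity in (4.2) or (3.1) gives the result. ∎

**Proposition 5.2.** *Assume $(\mathrm H^d)$. Then $\mathrm{cl}$ is injective on every quasi-projective scheme $V$ over $\overline{\mathbf Q}$. Consequently, Hodge-trivial cycles vanish on all quasi-projective schemes, and $(\mathrm H_0)$ holds.*

*Proof.* Let $\mathrm{cl}(z)=0$, and take $Z=\widetilde V\cup H_0$ as in (4.3). Pull $z$ back to $\widetilde V$ and extend it to a class $\bar z$ on $Z$. Then $\mathrm{cl}(\bar z)$ comes from $\mathcal H_{j+N}(H_0)$, which is spanned by the class of a linear subspace.

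Subtracting a multiple of that subspace, we may assume $\mathrm{cl}(\bar z)=0$. By (5.1), $\bar z$ is zero in $\overline{\mathrm{CH}}_{j+N}(Z)\cong\mathrm{CH}_j(V)$. For the last assertion, apply this to a quasi-projective model. ∎

We shall use Nori's theorem in the following form.

**Theorem** (Nori [18]). *Let $X$ be a smooth complex projective variety, and let $S$ parametrise its complete intersections of dimension $p$ and of a sufficiently large multidegree. For every smooth morphism $B\to S$, the induced family $\mathcal Y\subset X\times B$ satisfies $H^i(X\times B,\mathcal Y;\mathbf Q)=0$ for $i\le2p$.*

The first step of the next proof produces a cycle whose class is supported on a subvariety. Voisin [25] has related the problem of moving such a cycle into the subvariety to the Lefschetz standard conjecture. The following two steps turn our case of that problem into one about a zero-cycle on a smooth hypersurface.

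**Theorem 5.3.** *Assume $(\mathrm H_0)$. Then homological and numerical equivalence agree on all smooth complex projective varieties.*

*Proof.* First let $X$ be smooth, connected and projective over $\overline{\mathbf Q}$. Let $u\in\mathrm{CH}^e(X)$ have nonzero cohomology class. We look for $\alpha\in\mathrm{CH}_e(X)$ with $\deg(u\cdot\alpha)\ne0$.

*Step 1.* By Riemann–Roch, $u$ is a polynomial in the Chern classes of globally generated bundles. So there is a closed embedding $\phi:X\to W$ in a product of Grassmannians with $u=\phi^*w$ for some $w\in\mathrm{CH}^e(W)$. We may assume that $p=\dim W-e$ is positive.

By polarisability there is a Hodge class in $H_{2e}(X)$ that pairs nontrivially with $u$. Lift it to $\gamma\in\mathcal H_e(X)$, and let $z\in\mathrm{CH}^p(W)$ be the class with $\mathrm{cl}(z)=\phi_*\gamma$. Then $\deg(w\cdot z)\ne0$, and $\mathrm{cl}(z)$ vanishes on $W\setminus X$. It suffices to prove that
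$$z\in\phi_*\mathrm{CH}(X).\tag{5.4}$$

*Step 2.* Let $N=\dim W$, and put
$$W'=W\times\mathbf P^N,\qquad X'=X\times\mathbf P^N,\qquad z'=z\times\mathbf P^N .$$
Let $\eta=\eta_1+\eta_2$, where $\eta_1$ is very ample on $W$ and $\eta_2$ is the hyperplane class of $\mathbf P^N$. Embed $W'$ in $\mathbf P^m$ by a multiple of $\eta$ so large that $X'=W'\cap L$ for a linear subspace $L$.

Let $Y\subset W'_K$ be the generic complete intersection of dimension $p$ and large multidegree. It has a smooth model $\mathcal Y\subset W'\times B$, with $B$ open in the parameter space. Choose $o\in L(\overline{\mathbf Q})$, and consider the zero-cycle
$$y=z'|_Y-\deg(z'|_Y)\,[o]\qquad\text{on}\qquad Z=Y\cup L_K .$$

We claim that $y$ is Hodge-trivial. The same formula extends it to a class $\tilde y$ on $\mathcal Y\cup(L\times B)$. Off $L\times B$, its cycle class is pulled back from $\mathrm{cl}(z)|_{W\setminus X}=0$. So $\mathrm{cl}(\tilde y)$ is the image of some $\epsilon\in\mathcal H(L\times B)$.

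Since $y$ has degree zero, $\tilde y$ vanishes in $\mathrm{CH}(\mathbf P^m\times B)$ after we shrink $B$. The map $\mathcal H(L\times B)\to\mathcal H(\mathbf P^m\times B)$ is injective by the projective bundle formula. Hence $\epsilon=0$, which proves the claim.

*Step 3.* By (5.1), $y\in h\,\mathrm{CH}_1(Z)$. Restricting to $Z\setminus L=Y\setminus X'$ gives
$$z'|_Y\in\eta\,\mathrm{CH}_1(Y)+\operatorname{im}\mathrm{CH}_0(Y\cap X').$$
By repeated use of (1.3), all classes on $Y$ come from $W'$, and all classes on $Y\cap X'$ come from $X'$. So there are $\beta\in\mathrm{CH}(W')$ and $\alpha'\in\mathrm{CH}(X')$ such that
$$\omega=z'-\eta\beta-(\phi\times1)_*\alpha'\in\mathrm{CH}^p(W')$$
restricts to zero on $Y$. After we shrink $B$, it restricts to zero on $\mathcal Y$.

By Nori's theorem, $H^{2p}(W')\to H^{2p}(\mathcal Y)$ is injective. Thus $\omega$ is homologically trivial, and so $\omega=0$.

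Now apply the $\mathrm{CH}(W)$-algebra homomorphism
$$\mathrm{CH}(W')=\mathrm{CH}(W)[\eta_2]/(\eta_2^{N+1})\to\mathrm{CH}(W),\qquad\eta_2\mapsto-\eta_1 .$$
It kills $\eta$ and takes $z'$ to $z$. It also takes $(\phi\times1)_*\mathrm{CH}(X')$ into the ideal $\phi_*\mathrm{CH}(X)$. This proves (5.4).

*Step 4.* Let $X$ and $u$ be defined over $\mathbf C$. Spread them out to a smooth projective family $\mathcal X\to B$ over $\overline{\mathbf Q}$, with $B$ smooth and connected. Choose a smooth projective compactification $\overline{\mathcal X}$ and a point $b\in B(\overline{\mathbf Q})$.

The class of $u_b$ is nonzero and monodromy invariant. By semisimplicity, it pairs nontrivially with some invariant class. By the global invariant cycle theorem, that class extends to $\overline{\mathcal X}$ [5, §4]. So $u_b$ is homologically nontrivial as a cycle on $\overline{\mathcal X}$.

The case already treated gives $\alpha\in\mathrm{CH}(\overline{\mathcal X})$ with $\deg(u_b\cdot\alpha)\ne0$. Intersection numbers are constant in the family, so $\deg(u\cdot\alpha|_X)\ne0$. ∎

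Over $\mathbf C$, the equality of homological and numerical equivalence implies all the standard conjectures [14]. This proves part 1 of Theorem 0.3.

**Remark 5.5.** Conversely, the standard conjectures imply (5.4), and then $y=0$. They are therefore *equivalent* to the vanishing of the images of the particular zero-cycles $y$ on the smooth hypersurfaces of (3.2). By André's theorem [1], that vanishing also implies the Hodge conjecture for abelian varieties.

It remains to pass from cohomological to cycle-theoretic connectivity.

**Proposition 5.6.** *Assume $(\mathrm H^d)$. Let $i:\mathcal Y\to\mathcal X$ be a closed embedding, of codimension $c\ge1$, of smooth quasi-projective varieties over $\overline{\mathbf Q}$. If $H^a(\mathcal X,\mathcal Y;\mathbf Q)=0$ for $a\le2p+1$, then $i^*:\mathrm{CH}^p(\mathcal X)\to\mathrm{CH}^p(\mathcal Y)$ is bijective.*

*Proof.* Restriction is bijective on $H^{2p-1}$ and $H^{2p}$, hence on $\mathcal H$ in codimension $p$. So injectivity follows from (5.2).

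Let $y\in\mathrm{CH}^p(\mathcal Y)$ and write $\mathrm{cl}(y)=i^*\gamma$. Let $M$ be the blow-up of $\mathcal X\times\mathbf A^1$ along $\mathcal Y\times0$. Its fibre over 0 is $E+\widetilde{\mathcal X}$, where $E=\mathbf P(\mathcal N\oplus\mathcal O)$, $\mathcal N$ is the normal bundle, and $f:\widetilde{\mathcal X}\to\mathcal X$ is the blow-up along $\mathcal Y$. Write $\iota:E\to M$ and $\pi:E\to\mathcal Y$ for the natural maps.

The class of $\iota_*\pi^*y$ is $\mathrm{cl}(E)$ times the pull-back of $\gamma$. It vanishes on $M\setminus\widetilde{\mathcal X}$, where $E$ is principal. By (5.2), $\iota_*\pi^*y$ is the image of some $\beta\in\mathrm{CH}(\widetilde{\mathcal X})$.

Put $\zeta=c_1(\mathcal O_E(1))$, and define $\lambda:\mathrm{CH}(M)\to\mathrm{CH}(\mathcal Y)$ by
$$\lambda(x)=\pi_*\Big(\iota^*x\cdot\sum_{a=0}^{c-1}c_a(\mathcal N)\,\zeta^{c-1-a}\Big).$$
Since $\iota^*E=-\zeta$, we have $\lambda(\iota_*\pi^*y)=-y$. By the excess intersection formula [9, §6.3], $\lambda(\beta)=i^*f_*\beta$. Hence $y=-i^*f_*\beta$. ∎

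*Proof of (0.3), part 2.* By (5.2) and (5.3), only the two connectivity conjectures remain. Chow groups over any extension of $\overline{\mathbf Q}$ are direct limits of Chow groups of models. So it suffices to apply (5.6) to a cofinal system of models.

The weak Lefschetz conjecture [20, (1.5)] asserts that $\mathrm{CH}^p(X)\cong\mathrm{CH}^p(Y)$ for a smooth ample divisor $Y$ and $2p<\dim Y$. Here $H^a(X,Y)=0$ for $a\le\dim Y$. By the Leray spectral sequence, the same holds for every smooth projective model of the pair over a smooth base. Thus (5.6) applies.

Nori's conjecture [18] asserts that $\mathrm{CH}^p(X_K)\cong\mathrm{CH}^p(Y_K)$ for $p<\dim Y$. Here $Y$ is the generic complete intersection of large multidegree and $K\supset\mathbf C(S)$ is algebraically closed. Spread $X$ and $S$ over a variety $B_0$ over $\overline{\mathbf Q}$, obtaining $\mathcal S\to B_0$. The models whose base $B$ is smooth over $\mathcal S$ are cofinal.

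After we shrink $B_0$, such a model is a topologically locally trivial pair over $B_0$ [4]. One of its fibres is the pair in Nori's theorem for $X$. By the Leray spectral sequence, the relative cohomology of the model vanishes in degrees at most $2\dim Y$. Thus (5.6) applies for $p<\dim Y$. ∎
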